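# Asymptotically Good Tree Codes that are Testable with Polylogarithmically Many Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree code protects a stream causally, so that two messages that part at some time have encodings that remain far apart from then on. Explicit tree codes of constant rate and distance were found recently. Mour, Rosen and Rothblum asked whether tree codes can be *locally testable*. They obtained a tester with polynomially many queries for a relaxed notion in which the encoder is randomized. In this paper, we construct explicit linear tree codes of depth $n$, in the standard sense, that have constant rate, distance and alphabet size, and in which every prefix can be tested with $(\log n)^{O(1)}$ queries. We also show that $\Omega(\log n)$ queries are necessary.

## I. Introduction

Logs, protocol transcripts and records of long computations are produced one symbol at a time, and what has been written cannot be revised. Block codes are ill-suited to such data, since they need the whole message in advance. Tree codes, due to Schulman [2], are their causal counterpart. The setting is as follows.

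At each time $\tau\in\{0,\ldots,n-1\}$, an encoder reads a message packet $x_\tau$ and emits a coded packet $c_\tau$ that depends only on $x_0,\ldots,x_\tau$. Here $n$ is the *depth*, and the *rate* is the ratio of the two packet sizes. The code has *distance* $\delta$ if, whenever two messages first differ at time $\tau_0$, their encodings differ in at least $\delta L$ of the $L$ packets starting at $\tau_0$, for every $L\le n-\tau_0$.

Let $\mathscr C_t$ be the set of length-$t$ prefixes of codewords, and let $d(\cdot,\cdot)$ denote Hamming distance in packets. If two words $y,c$ of length $t$ first differ at time $\tau_0$, their *tree distance* is
$$\Delta(y,c)\triangleq \frac{d(y,c)}{t-\tau_0}.$$
Put $\Delta(y,y)=0$ and $\Delta(y,\mathscr C_t)=\min_{c\in\mathscr C_t}\Delta(y,c)$. A *local tester* reads a few packets of $y$ and has to tell members of $\mathscr C_t$ from words that are far from it. Tree distance dominates relative Hamming distance, so a tester for the former is also a tester for the latter.

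For three decades, explicit tree codes of constant distance had vanishing rate [3]–[5]; see [6] for an account. Dittmer and Ostrovsky [7] and Wang [8] have now given explicit constructions with constant rate and distance. Local testing of tree codes was introduced by Mour, Rosen and Rothblum [9], who went on to study proofs that grow along with a computation [10]. For each $h\ge3$, they obtain in [9] a tester with $\tilde O(n^{2/h})$ queries. It rejects words beyond a fixed distance that depends on $h$, and the code is *probabilistic*, meaning that its encoder tosses coins. We know of no earlier tree code in the standard sense, explicit or otherwise, shown to combine constant rate, constant distance and a sublinear tester.

*Our Results:* We answer the question of [9] for standard tree codes, with an exponentially smaller number of queries.

**Theorem I.1.** *There are constants $b$, $\delta>0$ and $C$ such that, for every $n\ge4$, an $\mathbb F_2$-linear tree code with the following properties can be constructed deterministically in time $n^{O(1)}$.*

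- *It has depth $n$, reads one bit and emits $b$ bits at each time, and has distance $\delta$.*
- *For every $t\le n$, a non-adaptive tester with at most $(\log n)^C$ queries accepts every word of $\mathscr C_t$, and rejects any other word $y$ with probability at least $\Delta(y,\mathscr C_t)/2$.*

By Proposition II.1, the number of queries is optimal up to the value of $C$. The depth is fixed in advance, and we make no attempt to keep $C$ small.

Our starting point is the streaming-code design of Krishnan and Kumar [1]. There, a few sparse check-sums are attached to an MDS codeword, and the same check-sums serve against two kinds of erasure patterns. A coefficient from outside the base field rules out cancellation, and diagonal interleaving makes the code causal. We let one set of sparse check-sums serve all time scales at once. In Construction-B, many diagonally interleaved copies of an MDS code, each with its own slope, are added onto the same parity symbols. This raises the distance from $1/\mathrm{polylog}(n)$ to a constant, at constant cost in rate and with local operations only. Construction-A supplies the weak testable code to which this is applied.

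Several other ingredients are borrowed.

- The dyadic layout and the reduction to bits follow [3], [4]. Shifts were used for tree codes in [5], and nested testable codes appear in [11].
- Appendix A adapts the local-correction analysis of [12] (see also [13], [14]) and the plane test of [15], [16].
- Re-encoding a tensor one direction at a time is in the spirit of [17], [18], and amplifying distance through an expander is in the spirit of [19].
- Lemma IV.1 certifies a Hall-type inequality with explicit matrix blocks, as is done in [20], [21] using Wronskians. Our proof uses valuations, and our block size depends only on the degree of the graph.

## II. Preliminaries

Let $[u,v]\triangleq\{u,\ldots,v\}$ and $r\triangleq\lceil\log n\rceil$. Logarithms are to the base 2.

### A. A Lower Bound on the Number of Queries

**Proposition II.1.** *Let a tree code have distance $\delta$. Suppose a tester accepts each word of $\mathscr C_t$, and rejects each $y$ with $\Delta(y,\mathscr C_t)\ge\delta/4$, with probability at least $2/3$. Then it makes at least $(\log(\delta t)-3)/3$ queries.*

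*Proof.* Fix $c\in\mathscr C_t$. Let $L$ be a power of two with $4/\delta\le L\le t$, and let $m=\lceil\delta L/4\rceil\le\delta L/2$. Obtain $y$ from $c$ by changing the $m$ packets that start at $\tau_0=t-L$.

If $c'\in\mathscr C_t$ agrees with $c$ before time $\tau_0+m$, then $\Delta(y,c')\ge m/L\ge\delta/4$. Otherwise $c'$ first differs from $c$ at some $\tau_1<\tau_0+m$. Let $\tau_2=\min\{\tau_0,\tau_1\}$. The words $y,c'$ agree before $\tau_2$, differ throughout $[\tau_2,\tau_1-1]$, and differ in at least $\delta(t-\tau_1)-m$ later places. Hence $\Delta(y,c')\ge\delta-m/L\ge\delta/2$.

Thus, when run on $c$, the tester must query one of these $m$ positions with probability at least $1/3$. The sets of positions for different $L$ are disjoint, and there are at least $\log(\delta t)-3$ of them. ∎

### B. Local Checks

A *check* is a linear condition on some of the coded packets that all codewords satisfy. For a word $y$ of length $t$, let $v(y)$ count the violated checks among those that involve only positions in $[0,t-1]$.

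**Definition II.1.** A linear tree code is *$K$-local* if the following hold.

- Each coded packet is a linear function of the current message packet and at most $K$ earlier coded packets, and is used in this way by at most $K$ later ones.
- There is a family of checks, each involving at most $K$ positions and with each position in at most $K$ checks, such that $d(y,\mathscr C_t)\le K\,v(y)$ for all $t$ and all $y$ of length $t$.

**Lemma II.2.** *A $K$-local tree code has a tester as in Theorem I.1 with $O(K^4\log n)$ queries.*

*Proof.* Choose $j\in[0,\lceil\log t\rceil]$ at random, and then one of the last $\min\{2^j,t\}$ positions. Verify all checks whose last position is the chosen one. This takes at most $K^2$ queries.

Let $y\notin\mathscr C_t$, and let $\tau_0$ be the length of the longest prefix of $y$ that is a codeword prefix. Every violated check ends in $[\tau_0,t-1]$. With $j=\lceil\log(t-\tau_0)\rceil$, we see that the rejection probability is at least
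$$\frac{v(y)}{2K(r+1)(t-\tau_0)}.$$
Every word of $\mathscr C_t$ differs from $y$ at or before time $\tau_0$. Hence $\Delta(y,\mathscr C_t)\le Kv(y)/(t-\tau_0)$. Repeating the test $2K^2(r+1)$ times gives rejection probability at least $1-e^{-\Delta}\ge\Delta/2$. ∎

It therefore suffices to construct $r^{O(1)}$-local codes.

### C. Diagonal Interleaving

In diagonal interleaving, each coordinate of a block code is shifted in time by its own amount. Section IV uses ordinary shifts inside a packet. Across packets we use the bitwise sum $\oplus$, which respects dyadic intervals.

Let $G_\ell\triangleq[0,2^\ell-1]$, regarded as a group under $\oplus$. An *$\ell$-block* is an interval $j2^\ell+G_\ell$, which we identify with $G_\ell$. A *stream* is a function on a block. Write $(D^sf)(g)\triangleq f(g\oplus s)$.

For $w$ a power of four, [22] constructs in polynomial time a list $s_0,\ldots,s_{w-1}\in G_r$ on which every non-trivial character has average at most $\lambda=r/\sqrt w$ in absolute value. Let $s_{i,\ell}$ consist of the $\ell$ low-order bits of $s_i$. Let $f,f'$ be non-negative real functions on $G_r$. Expanding in characters, and separating those that are trivial on $G_\ell$, gives
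$$\Big|\frac1w\sum_{g,i}f(g)f'(g\oplus s_{i,\ell})-2^{-\ell}\sum_J f(J)f'(J)\Big|\le\lambda\|f\|_2\|f'\|_2. \tag{1}$$
Here $J$ runs over the $\ell$-blocks and $f(J)=\sum_{g\in J}f(g)$. If both supports have size at most $\mu$, the Cauchy–Schwarz inequality yields
$$\frac1w\sum_{g,i}f(g)f'(g\oplus s_{i,\ell})\le(\mu2^{-\ell}+\lambda)\|f\|_2\|f'\|_2. \tag{2}$$

## III. Local Tree Codes with Inverse Polylogarithmic Distance

### A. A Nested Family of Block Codes

Let $\rho=1/(8r(r+1))$. Let $w$ be the least power of four with $\lambda=r/\sqrt w\le\rho^2/72$, and let $p=\lfloor\rho w\rfloor$. For $0\le\ell\le r$, set
$$I_\ell\triangleq[0,\,w-2p(r-\ell)-1].$$
Then $w=r^{O(1)}$ and $|I_0|\ge w/2$. Let $\mathbb F=\mathbb F_{2^e}$, where $2^e>w$, and fix distinct non-zero $\theta_0,\ldots,\theta_{w-1}\in\mathbb F$. We choose $e$ in Section IV. No bound in this section depends on it.

For $1\le\ell\le r$, let $H_\ell$ be the following system of equations on streams $(f_i)_{i\in I_\ell}$, imposed at every $g$:
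$$\sum_{i}\theta_i^{j}f_i(g)=0\quad(0\le j<p),\qquad \sum_{i}\theta_i^{j}f_i(g\oplus s_{i,\ell})=0\quad(p\le j<2p). \tag{3}$$
Thus one MDS code is read straight across the streams, and another is read diagonally. We regard $H_\ell$ as a matrix with $2p$ rows over the commutative ring $R_\ell=\mathbb F[D^s:s\in G_\ell]$.

An *array* is a family of streams on $G_\ell$ with three or four indices, called *directions*. Fixing all indices but one gives a *fibre*. Fixing one index of a four-index array gives a *slice*. For $\ell_m\in\{\ell-1,\ell\}$, let $Q(\ell_1,\ell_2,\ell_3)$ and $Q(\ell_1,\ldots,\ell_4)$ consist of the arrays whose $m$-th index ranges over $I_{\ell_m}$, and whose fibres in direction $m$ satisfy $H_1,\ldots,H_{\ell_m}$. These codes are closed under $R_\ell$-linear combinations.

**Lemma III.1.** *There is a $K_1=r^{O(1)}$ such that the following hold whenever all $\ell_m\ge1$.*

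1. *A non-zero word of $Q$ has at least $2^{\ell_1}$ non-zero entries.*
2. *An array that violates $v$ of the scalar equations of $Q$ differs from some word of $Q$ in at most $K_1v$ entries.*

The proof is given in Appendix A.

We also need to solve $H_\ell$ by local steps. Let $U$ consist of the last $2p$ columns of $H_\ell$. Replacing every $D^s$ by $1$ turns $U$ into an invertible Vandermonde matrix $U_0$. The entries of $\mathrm{Id}+U_0^{-1}U$ lie in the ideal generated by the $\ell$ elements $1+D^{2^j}$, $0\le j<\ell$, each of which has square zero. Hence $(\mathrm{Id}+U_0^{-1}U)^{r+1}=0$, and $U$ is invertible.

Consequently, any streams $f=(f_i)_{i\in I_{\ell-1}}$ have a unique extension $(f,u)$ satisfying $H_\ell$. Consider the iteration
$$u^{(0)}=0,\qquad u^{(j)}=u^{(j-1)}+U_0^{-1}H_\ell\,(f,u^{(j-1)}). \tag{4}$$
Each step multiplies $u^{(j-1)}-u$ by $\mathrm{Id}+U_0^{-1}U$, so $u^{(r+1)}=u$. In one step, an entry is computed from at most $2w$ entries, and an entry is used at most $4p\le w$ times.

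### B. Construction-A

The depth is $2^r$. A message packet has entries in $\mathbb F$ indexed by $I_0^4$. We attach an array to every block. The array of a $0$-block $\{\tau\}$ is $x_\tau$.

For an $\ell$-block $J$ with $\ell\ge1$, start with the arrays of its two halves. Together they form a word of $Q(\ell-1,\ell-1,\ell-1,\ell-1)$, which we call the *input* of $J$. For $m=1,2,3,4$ in turn, run (4) on every fibre in direction $m$, and adjoin the last iterate to the array. The result is the array of $J$, and it lies in $Q(\ell,\ell,\ell,\ell)$. As extensions are unique, every word of this code is the array of its own $I_0^4$ part.

This computation has $S\triangleq4(r+1)$ *stages*, one for each direction and iterate. A stage produces $2p$ slices. Each is an $R_\ell$-linear combination of slices of the current array, and hence lies in the code $Q$ of the other three directions.

All stages are transmitted, including the iterates that are not adjoined. An entry at position $g$ in stage $h\in[1,S]$ of an $\ell$-block is sent at time
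$$g+(S+h)2^\ell ,$$
if this time is below $2^r$. The message packet $x_\tau$ is sent at time $\tau$. Unused slots are set to zero.

The stages of a block occupy consecutive time intervals, which begin after all stages of its halves have ended. So the encoder is causal. A packet needs at most $w^4+rS\cdot2pw^3\le 2w^4$ entries, and we pad it to $M\triangleq2w^4$ entries.

**Proposition III.2.** *Construction-A gives an $r^{O(1)}$-local tree code of rate at least $1/32$ and distance $\eta\triangleq1/(2(2S+1)M)$.*

*Proof.* The rate is $|I_0|^4/M\ge1/32$.

*(Distance)* Let the first non-zero message packet be at $\tau_0$, and consider the window of length $L$ starting there. If $L<2(2S+1)$, the packet at $\tau_0$ suffices. Otherwise take the largest $\ell$ with $(2S+1)2^\ell\le L$. By Lemma III.1, the array of the $\ell$-block containing $\tau_0$ has at least $2^\ell$ non-zero entries. All are sent by the end of the window, and by causality none is sent before $\tau_0$. They occupy at least $2^\ell/M\ge\eta L$ packets.

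*(Checks)* Local encodability follows from (4). We take as checks:

- (a) the equation (4) for each transmitted entry, and the vanishing of unused slots;
- (b) the equations of $Q$ for each slice produced in a stage;
- (c) the equations of $Q(\ell,\ell,\ell,\ell)$ for the array of each block.

Each check involves $r^{O(1)}$ positions, and each position lies in $r^{O(1)}$ checks.

*(Choice of a nearby codeword)* Let $y$ have length $t$, and put $v=v(y)$. Call a block *complete* if its message packets and all its stages are sent before time $t$. Halves of complete blocks are complete, and the maximal complete blocks partition $[0,t-1]$.

Decode the received array of each maximal complete block using (c) and Lemma III.1, leaving $0$-blocks as they are. This defines a message $x^*$. Call an entry of $y$ *wrong* if it disagrees with the encoding of $x^*$. The arrays of the maximal complete blocks contain at most $K_1v$ wrong entries in all. This accounts for the message entries, and unused slots contribute at most $v$ more.

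*(Errors do not accumulate)* Let $J$ be an $\ell$-block with some stage entry in $y$. Its halves are complete, so its input lies within the arrays just decoded. Let $\zeta_J$ be the number of wrong input entries of $J$, plus the number of violated checks (a) and (b) belonging to its stages. Summing over all $r$ levels,
$$\sum_J\zeta_J\le(rK_1+1)v.$$
It remains to show that the stages of $J$ contain at most $6wK_1M\zeta_J$ wrong entries.

If $\zeta_J=0$, there are none, by (a). If $3wK_1\zeta_J\ge2^{\ell-1}$, the bound holds because the stages have at most $M2^\ell$ entries. So assume $0<3wK_1\zeta_J<2^{\ell-1}$, which forces $\ell\ge2$.

We show by induction on the stage that, in each fully received slice, the number of wrong entries is at most $K_1$ times the number of its own violated checks (b). Suppose this holds before some stage. The input and the earlier stages then have at most $K_1\zeta_J$ wrong entries. By (a), the received part of the present stage has at most
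$$\zeta_J+wK_1\zeta_J\le2wK_1\zeta_J$$
wrong entries. If the stage is fully received, Lemma III.1 places each of its slices within $K_1\zeta_J$ of a word of $Q$. That word differs from the correct slice in at most $3wK_1\zeta_J<2^{\ell-1}$ entries, so it *is* the correct slice. The bound of Lemma III.1 now completes the induction.

At most one stage is received in part. The total is therefore at most $3wK_1\zeta_J$. ∎

## IV. Local Tree Codes with Constant Distance

### A. Superposed Diagonal Check-Sums

Let $\pi_0,\ldots,\pi_{k-1}$ be injective partial maps on the time axis. We say that time $\tau$ *reads* the packets at the times $\pi_\nu(\tau)$. Let $A=2k$, and let $\Gamma=(\gamma_{ij})_{0\le i,j<A}$ be a Cauchy matrix over a field $\mathbb F'$. All its square sub-matrices are non-singular. Hence it maps a vector with $m\ge1$ non-zero coordinates to a vector with at most $m-1$ zero coordinates.

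Let each packet $y_\sigma$ consist of $A$ polynomials $y_{\sigma,j}\in\mathbb F'[z]$. Define the packet $q_\tau$ by
$$q_{\tau,i}\triangleq\sum_{\nu=0}^{k-1}z^{\nu i}\sum_{j=0}^{A-1}\gamma_{ij}\,z^{\nu j}\,y_{\pi_\nu(\tau),j},\qquad 0\le i<A, \tag{5}$$
omitting the terms in which $\pi_\nu(\tau)$ is undefined. With $z$ read as a delay, the $\nu$-th term is the parity of an MDS code, interleaved diagonally with slope $\nu$.

**Lemma IV.1.** *Let $Z$ be a set of times, each of which reads a non-zero packet and yet has $q_\tau=0$. Then the times in $Z$ together read at least $|Z|/2$ distinct non-zero packets.*

*Proof.* We use the following observation twice. Take $B$ affine functions of one variable with distinct slopes, and at each of several points count the functions that attain the minimum. Then
$$\sum_{\text{points}}(\text{count}-1)\le B-1. \tag{6}$$
This holds because a minimizing slope at a larger point cannot exceed any minimizing slope at a smaller point.

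*(One packet)* Let $\mathrm{ord}$ denote the order of vanishing at $z=0$. For $y_\sigma\ne0$, put
$$\mu_\sigma(\nu)\triangleq\min_j\,(\mathrm{ord}\,y_{\sigma,j}+\nu j),$$
and let $m_\sigma(\nu)$ be the number of indices $j$ attaining the minimum. By (6),
$$\sum_\nu(m_\sigma(\nu)-1)\le A-1. \tag{7}$$
The polynomial $\sum_j\gamma_{ij}z^{\nu j}y_{\sigma,j}$ has order at least $\mu_\sigma(\nu)$. Call $i$ *exceptional* for $(\sigma,\nu)$ if its order is larger. Applying the Cauchy property to the coefficients of $z^{\mu_\sigma(\nu)}$ shows that at most $m_\sigma(\nu)-1$ indices are exceptional.

*(One check-sum)* Let $\tau\in Z$, and consider only those $\nu$ for which $y_{\pi_\nu(\tau)}\ne0$. By (6), the functions $i\mapsto\mu_{\pi_\nu(\tau)}(\nu)+\nu i$ have a unique minimizer $\nu$ for at least $A-k+1$ values of $i$. Each such $i$ is exceptional for $(\pi_\nu(\tau),\nu)$. Otherwise one term of (5) would have smaller order than all the others, and $q_{\tau,i}$ would be non-zero. Thus
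$$A-k+1\le\sum_\nu\big(m_{\pi_\nu(\tau)}(\nu)-1\big).$$

Sum this over $\tau\in Z$. By injectivity, each pair $(\sigma,\nu)$ occurs at most once. By (7), the number of non-zero packets read is at least $|Z|(k+1)/(2k-1)$. ∎

**Example IV.1.** Let $k=2$ and $A=4$. If the polynomials of a packet have orders $(0,0,0,0)$, the packet can have three exceptional indices at slope $0$, but none at slope $1$. Orders $(3,2,1,0)$ reverse these roles. Orders $(1,0,0,0)$ allow two at slope $0$ and one at slope $1$. In each case the total is $A-1=3$. Since (7) does not grow with the number of slopes, all time scales can share the same parity symbols.

### B. Construction-B

Let $w'$ be the least power of four with $\lambda'=r/\sqrt{w'}\le\sqrt\eta/2$, and let $(s'_i)$ be the corresponding list from Section II-C. Take as the $\pi_\nu$ the $k=rw'=r^{O(1)}$ maps
$$\tau\mapsto(\tau\oplus s'_{i,\ell})-2^\ell\quad(\tau\ge2^\ell),\qquad 0\le\ell<r,\quad 0\le i<w'.$$
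Each is injective and sends $\tau$ to an earlier time.

Let $\mathbb F'=\mathbb F_{2^{e'}}$ with $e'=\lceil\log2A\rceil$. In Construction-A, choose $e=2kA^2e'$. There is no circularity, since $\eta$ does not depend on $e$, and $2^e>w$ because $k\ge1/\eta>w$. A coded packet $y_\tau$ of Construction-A can then be viewed as $A$ polynomials over $\mathbb F'$ of degree less than $2kAM$. Construction-B emits $(y_\tau,q_\tau)$ at time $\tau$.

**Proposition IV.2.** *Construction-B gives an $\mathbb F_2$-linear, $r^{O(1)}$-local tree code of depth $2^r$, rate at least $1/96$ and distance $1/48$. Its message packets have $\kappa=r^{O(1)}$ bits.*

*Proof.* The shifts in (5) raise degrees by less than $2kA$. Hence $q_\tau$ is at most twice as long as $y_\tau$, which gives the rate.

*(Distance)* Consider a window of length $L$ starting at the first non-zero message packet, and let $\omega$ be the number of non-zero coded packets in it. The case $L<4$ is immediate. Otherwise choose $\ell$ with $2^\ell\le L/4<2^{\ell+1}$.

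The first $2^\ell$ times of the window carry at least $\eta2^\ell$ non-zero packets $y_\tau$, and meet at most two $\ell$-blocks. In one of these blocks, the set $X$ of times with $y_\tau\ne0$ has size at least $\eta2^{\ell-1}$. The next $\ell$-block lies inside the window. Let $Y$ be the set of its times that read no non-zero packet. Applying (1) to the indicators of $Y-2^\ell$ and $X$ gives
$$|X||Y|2^{-\ell}\le\lambda'\sqrt{|X||Y|},$$
so $|Y|\le2^{\ell-1}$.

At least $2^{\ell-1}>L/16$ times in the window therefore read a non-zero packet. All the non-zero packets they read lie in the window. By Lemma IV.1, at most $2\omega$ of these times have $q_\tau=0$, and clearly at most $\omega$ have $q_\tau\ne0$. Hence $\omega\ge L/48$.

*(Locality)* Let Construction-A be $K$-local, and add the check (5) for each $\tau$. Given a word with $v$ violated checks, its first components can be made a codeword prefix by at most $Kv$ changes. A second component then needs changing only if its check was violated or it reads a changed packet. This happens at most $v+kKv$ times. Local encodability is clear from (5). ∎

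### C. Reduction to a Constant Alphabet

By [23], there are constants $b_1,\delta_1>0$ and an explicit linear block code that maps $96\kappa$ bits to $\kappa$ symbols of $b_1$ bits each, with minimum distance at least $\delta_1\kappa$.

**Proposition IV.3.** *Suppose a linear tree code of depth $8\kappa$ and distance $\delta_0$ is given, which reads one bit and emits $b_0$ bits at each time. Then one can construct, in time $n^{O(1)}$, an $r^{O(1)}$-local tree code of depth $n$ and distance $\min\{\delta_0,\delta_1/96\}$, which reads one bit and emits $1+b_1+2b_0$ bits.*

*Proof.* Divide time into *frames* of length $\kappa$, and feed the message bits of frame $j$ to Construction-B as its $j$-th packet. Each output symbol has three parts:

- the current message bit;
- during frame $j+1$, one symbol of the block encoding of the $j$-th coded packet (zero during frame $0$);
- the outputs of the given tree code, a fresh copy of which starts at every multiple of $4\kappa$, so that at most two copies are running.

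*(Distance)* Consider a window of length $L$ starting at the first non-zero bit. If $L\le4\kappa$, one copy of the given code covers it. Otherwise the window contains the full block encodings of at least $L/\kappa-2\ge L/(2\kappa)$ consecutive packets, beginning with the first non-zero one. These give at least $\delta_1L/96$ non-zero symbols.

*(Locality)* Let Construction-B be $K$-local. Read a packet off each completed frame by a fixed linear left inverse of the block encoder. Each output symbol is a linear function of the last $8\kappa$ message bits and at most $K$ packets read off earlier frames. Take these relations as checks, together with the checks of Construction-B on the packets read off.

Let a word violate $v$ checks. If $v=0$, the relations show by induction on time that it is a codeword prefix. Suppose $v\ge1$. The packets read off differ in at most $Kv$ places from the encoding of some message. Complete this message with the received message bits of the last two frames.

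The received message bits of frame $j$ agree with this message unless packet $j$ is wrong or a relation is violated in frame $j+1$. Thus at most $(K+1)v$ frames contain wrong message bits. Outside these frames, a symbol is correct unless its relation is violated or uses a wrong bit or packet. Each bit or packet is used by $r^{O(1)}$ relations, so the number of wrong symbols is $r^{O(1)}v$. ∎

*Proof of Theorem I.1.* Short codes are found by the standard search. Consider $c_\tau=\sum_{j\le\tau}x_{\tau-j}\,a_j$, with the $a_j$ drawn uniformly from $\mathbb F_2^6$. If $x_0=1$, the first $L$ output symbols are uniform, and at least half of them vanish with probability at most $2^L2^{-3L}$. Summing over the $2^{L-1}$ messages and over all $L$ gives at most $1/2$. Hence a linear tree code of depth $m$ and distance $1/2$ can be found in time $2^{O(m)}$.

Write $\kappa(n)$ for the packet size at depth $n$. Put $n_1=8\kappa(n)$ and $n_2=8\kappa(n_1)$. Then $n_2=(\log\log n)^{O(1)}$, so the search at depth $n_2$ takes time $n^{o(1)}$. Apply Proposition IV.3 once to reach depth $n_1$, and again to reach depth $n$. The resulting code is $r^{O(1)}$-local, with constant alphabet size and distance. Lemma II.2 provides the tester. ∎

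## Appendix A: Proof of Lemma III.1

For $j\in\{\ell-1,\ell\}$ with $j\ge1$, let $T_j$ be the set of $w$-tuples of streams on $G_\ell$ that satisfy $H_j$ with the sums in (3) extended over all $i\in[0,w-1]$. After padding with zero streams, a fibre of $Q$ in direction $m$ lies in $T_{\ell_m}$.

Let $C_0,C_1\subseteq\mathbb F^w$ be the MDS codes defined by the two halves of (3), without the shifts. Both have dimension $w-p$ and distance $p+1>\rho w$.

**1) Distance.** Let $0\ne f\in T_j$. Consider the set of $g$ with $(f_i(g))_i\ne0$, and the set of $g$ with $(f_i(g\oplus s_{i,j}))_i\ne0$. Let $\mu$ be the larger of their sizes. Then $f$ has at least $\rho w\mu$ non-zero entries. Each non-zero entry $f_i(g)$ has $g$ in the first set and $g\oplus s_{i,j}$ in the second. By (2), there are at most $w(\mu2^{-j}+\lambda)\mu$ such entries.

Hence $\mu\ge(\rho-\lambda)2^j$, and $f$ has at least $\rho(\rho-\lambda)w2^j\ge2^j$ non-zero entries. This proves the first claim.

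**2) Agreement of planes.** Let $C$ be a tensor product of three codes, each equal to $C_0$ or $C_1$. Suppose that each of the $3w$ axis-parallel planes of the cube $[0,w-1]^3$ is assigned a word of its two-fold product code. Let $P$ be the number of pairs of crossing planes that *conflict*, that is, disagree on their common line. We claim that some word of $C$ agrees with all but at most $12P/(\rho^2w)$ planes.

Two conflicting planes disagree in more than $\rho w$ points. The third plane through any such point conflicts with one of the two. So one of the two is *heavy*, meaning that it has at least $\rho w/2$ conflicts. The number $h$ of heavy planes is at most $4P/(\rho w)$, and the other, *light*, planes are pairwise consistent.

If $h\ge\rho w$, then $3w\le12P/(\rho^2w)$ and the claim is trivial. Otherwise $h\le p$, and we can select $w-p$ light planes in each direction. Their common grid is an information set, and so determines a word of $C$. This word agrees with each selected plane on an information set of that plane, and hence on all of it. Any other light plane meets the selected planes in a set containing an information set, so the word agrees with it too. The claim follows.

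**3) Testing the product of three codes $T_j$.** Let $f$ be an array indexed by $[0,w-1]^3$ that violates $v$ of the equations requiring its fibres in direction $m$ to lie in $T_{\ell_m}$. We show that it can be corrected by changing at most $K_0v$ entries, where $K_0=r^{O(1)}$.

A *vertex* is a pair $V=(g,\alpha)\in G_\ell\times\{0,1\}^3$. Its *view* is the cube of values
$$f_V(i_1,i_2,i_3)\triangleq f_{i_1,i_2,i_3}\big(g\oplus\alpha_1s_{i_1,\ell_1}\oplus\alpha_2s_{i_2,\ell_2}\oplus\alpha_3s_{i_3,\ell_3}\big).$$
The equations say exactly that every view lies in its local code $C_{\alpha_1}\otimes C_{\alpha_2}\otimes C_{\alpha_3}$. Each equation is seen by four vertices, so the number $\beta$ of views outside their local code is at most $4v$.

For each direction $m$ and index $i$, join $V$ by an edge labelled $(m,i)$ to the vertex obtained by flipping $\alpha_m$ and replacing $g$ with $g\oplus s_{i,\ell_m}$. The two views show the same entries on the plane $i_m=i$.

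Give each vertex an *opinion* $W_V$ in its local code. Initially this is its view if the view is valid, and zero otherwise. An edge is *disputed* if the two opinions differ on its plane. At most $3w\beta$ edges are disputed at the start. As long as changing a single opinion reduces their number, make such a change. The process stops after at most $3w\beta$ changes. Let $\phi(V)$ be the number of disputed edges at $V$ at the end.

Assign to each plane of $V$ the opinion of the corresponding neighbour. Suppose that the planes $(m,i)$ and $(m',i')$, with neighbours $V'$ and $V''$, conflict. The edge $(m',i')$ at $V'$ and the edge $(m,i)$ at $V''$ lead to the same vertex, so one of these two edges is disputed. The number of conflicts is therefore at most $\sum_{V'\sim V}\phi(V')$, where the sum runs over the $3w$ edges at $V$. Since no change of $W_V$ helps, part 2) gives
$$\phi(V)\le\frac{12}{\rho^2w}\sum_{V'\sim V}\phi(V').$$

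Multiply by $\phi(V)$ and sum over $V$. The support of $\phi$ has size at most $6w\beta$. Applying (2) for each $\alpha$ and $m$, we obtain
$$\frac{\rho^2w}{12}\|\phi\|_2^2\le3w\big(6w\beta\,2^{1-\ell}+\lambda\big)\|\phi\|_2^2 .$$
There are two possibilities.

- $\phi\ne0$: As $\lambda\le\rho^2/72$, we get $2^\ell\le864w\beta/\rho^2$. Setting all $w^32^\ell$ entries to zero then costs $r^{O(1)}v$.
- $\phi=0$: The eight vertices that see a given entry are connected by edges whose planes contain it. The opinions are thus the views of a single array, which satisfies all the equations. It differs from $f$ only in views that were invalid or whose opinion changed, and hence in at most $(1+3w)\beta w^3$ entries.

**4) The remaining equations.** Let $f$ violate $v$ equations of $Q$. Pad its first three directions with zero streams. Apply part 3), separately for each value of the fourth index if there is one. This gives an array $f^*$ within $K_0v$ entries of $f$, whose fibres in each direction $m\le3$ lie in $T_{\ell_m}$.

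If $(K_0+1)v\ge2^{\ell-1}$, the zero word is within $2w^4(K_0+1)v$ entries of $f$. So assume $(K_0+1)v<2^{\ell-1}$.

Let $\psi$ be one of the following operations along a direction $m$: applying a row of $H_j$ with $j\le\ell_m$, or extracting a padded stream. Choose $m'\le3$ with $m'\ne m$. The fibres of $\psi f^*$ in direction $m'$ are $R_\ell$-linear combinations of fibres of $f^*$, so they lie in $T_{\ell_{m'}}$.

Now $\psi f$ has at most $v$ non-zero entries, and changing one entry of $f$ changes at most one entry of $\psi f$. Hence $\psi f^*$ has fewer than $2^{\ell-1}$ non-zero entries, and by part 1) it vanishes. As this holds for every $\psi$, the array $f^*$ is a zero-padded word of $Q$. The second claim follows with $K_1=2w^4(K_0+1)$. ∎
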